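\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\CP}{\mathbb CP^1}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}

\title[Global Geometry of the Hitchin Metric]{Global Geometry of the Hitchin Metric: Sharp Logarithmic Bounds for the Curvature and the Injectivity Radius}
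\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate Hitchin's hyperk\"ahler metric on the whole moduli space, singular Hitchin fibers included. We allow any rank, any compact Riemann surface, and parabolic or untwisted irregular poles with generic weights. At distance $r$ from a base point, the curvature is $O(\log r)$ and the injectivity radius is at least a multiple of $(\log r)^{-1/2}$. Over a closed surface of genus at least two, both rates are attained in every rank, and the largest Hitchin fibers have diameter comparable to $(\log r)^{1/2}$. The curvature is also unbounded for rank two irregular Higgs bundles over $\CP$ once the real dimension of the moduli space exceeds four.
\end{abstract}

\maketitle

\section{Introduction}

Moduli spaces of Higgs bundles carry complete noncompact hyperk\"ahler metrics \cite{Hit1,Kon,BB}, and a basic problem is to understand their ends. In real dimension four the relevant models are the ALG and ALG$^\ast$ gravitational instantons, whose curvature tends to zero \cite{FMSW1,CL,FMSW2,Cao2,Cao3}. In higher dimensions the metrics are expected to be ``quasi-ALG'' \cite[Sec.~2.2]{Fre1}, but much less is known.

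The main line of work follows the conjecture of Gaiotto, Moore and Neitzke \cite{GMN}, and compares the Hitchin metric $g_{L^2}$ with the semiflat metric along rays with smooth spectral curve \cite{MSWW,DN,Fre2,Moc2,FMSW1}. Chen and Li \cite{CL} obtained such a comparison along generic curves of rank two irregular Higgs bundles over $\CP$. In rank two there are also comparisons along strata of the singular locus \cite{Moc3,HHL}, curvature asymptotics along generic rays \cite{Swo}, and a formula for the volume growth \cite{Cao1}. The constants in these comparisons depend on the ray, or on a compact family of rays. They can be made uniform in dimension four \cite[Sec.~6.4]{CL}, where there are finitely many singular fibers. In higher dimensions the discriminant reaches infinity, and the spectral curves over it may be reducible or nonreduced. We know of no earlier bound for the curvature or the injectivity radius on the whole end of these spaces.

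In this paper we prove such bounds and show that they are optimal. Let $\M$ be a moduli space of $\mathrm{SL}(n,\mathbb C)$-Higgs bundles over a compact Riemann surface $\Sigma$, with poles along a finite set $S$ as in Biquard and Boalch \cite{BB}. The poles may be strongly parabolic, weakly parabolic, or untwisted irregular of any order, and their leading terms need not be regular. We assume that the parabolic weights are generic (Assumption \ref{generic}). For $S=\varnothing$ this means that the rank and the degree are coprime. Let $H$ be the Hitchin map and put
\[\Lambda(x)=\log(3+|H(x)|).\]
If $r$ is the distance from a base point, then $\Lambda\leqslant C\log(3+r)$ by Lemma \ref{dist}.

\begin{theorem}\label{main}
There are positive constants $c,C_0,C_1,\ldots$ such that at every point of $\M$,
\[|\nabla^k\Rm|\leqslant C_k\Lambda^{1+k/2}\quad(k\geqslant0),\qquad \inj\geqslant c\,\Lambda^{-1/2}.\]
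\end{theorem}

No condition is imposed on the spectral curve. For Hitchin's original moduli spaces the theorem gives the true order of growth. We write $\asymp$ for equality up to positive constant factors.

\begin{theorem}\label{sharp}
Let $S=\varnothing$, let $\Sigma$ have genus at least two, and let the rank $n\geqslant2$ be coprime to the degree. Let $B_r$ be the ball of radius $r$ about a base point of $\M$. As $r\to\infty$,
\[\sup_{B_r}|\Rm|\asymp\log r,\qquad \inf_{B_r}\inj\asymp\frac1{\sqrt{\log r}},\qquad \sup_{x\in B_r}\diam H^{-1}(H(x))\asymp\sqrt{\log r}.\]
Diameters are measured with the distance of $\M$.
\end{theorem}

In the setting of \cite{CL}, the real dimension is $4(N-3)$, where $N$ is the total order of the poles. The ALG and ALG$^\ast$ models occur for $N=4$. The geometry changes as soon as $N>4$.

\begin{theorem}\label{irreg}
Let $\Sigma=\CP$ and $n=2$. Suppose that at least one pole is irregular and that $N\geqslant5$. Then there are points $x_j\in\M$ with $\Lambda(x_j)\to\infty$ and $|\Rm|(x_j)\asymp\Lambda(x_j)$.
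\end{theorem}

Metrics defined by a Lie structure at infinity, such as quasi-asymptotically conical and quasi-fibered boundary metrics, have bounded curvature \cite{ALN}. Hence the metrics in Theorems \ref{sharp} and \ref{irreg} belong to no such class, and a definition of ``quasi-ALG'' that includes them must allow unbounded curvature. On the other hand, there is no bubbling below the scale $\Lambda^{-1/2}$. If $\Lambda(x_j)\to\infty$, then Theorem \ref{main}, Lemma \ref{dist} and Cheeger--Gromov compactness show that $(\M,\Lambda(x_j)g_{L^2},x_j)$ subconverges smoothly to a complete hyperk\"ahler manifold of the same dimension and of bounded geometry. The logarithmic rate is the one suggested by the Ooguri--Vafa model for a nodal fiber \cite{GW,GMN}. Theorem \ref{main} says that no other degeneration of the spectral curve is worse.

We do not construct approximate solutions. The strategy is:
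\begin{itemize}
\item Show that a unit tangent vector, viewed as a harmonic form on $\Sigma$, cannot concentrate below a scale polynomial in $(3+|H|)^{-1}$.
\item Show that the Laplacian on trace-free endomorphisms has first eigenvalue at least $c/\Lambda$. A smaller eigenvalue would produce a subbundle of nonintegral degree.
\item Combine these facts with Trudinger's inequality to bound the second fundamental form of the space of solutions by $C\Lambda^{1/2}$.
\item For the lower bounds, find rational curves in singular fibers that are swept out by circles of length $O(\Lambda^{-1/2})$.
\end{itemize}
The Gauss formula for the curvature of $\M$ is well known \cite{BS,Bie,Swo}. Bielawski \cite{Bie} combined it with Kato's inequality and a borderline Sobolev inequality in a different setting, that of framed solutions on a surface with boundary. A spectral bound of order $1/\log t$ appears in Na's gluing construction for rays of $\mathrm{SU}(1,2)$-Higgs bundles \cite{Na}. Near the poles we follow the main estimate of Simpson \cite{Sim2} and Mochizuki \cite{Moc1}, making it uniform over $\M$, and we use logarithmic convexity as in \cite{AN}. The rational curves are Higgs versions of the Hecke curves of \cite{NR}. We do not treat twisted poles, and we do not identify the rescaled limits.

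Section 2 fixes the notation and collects standard estimates. Section 3 deals with the poles; only the first paragraph of the proof of Proposition \ref{nonconc} is needed when $S=\varnothing$. We prove the spectral gap in Section 4 and Theorem \ref{main} in Section 5. Section 6 contains the proofs of Theorems \ref{sharp} and \ref{irreg}.

\section{Preliminaries}

\subsection{Irregular Higgs bundles and the moduli space}
Give $\Sigma$ a smooth conformal metric of area one, and put $\Sigma^\circ=\Sigma\setminus S$. Around the points of $S$ fix disjoint closed coordinate disks $\{|z|\leqslant1\}$. We view each punctured disk as a half cylinder with coordinate $w=-\log z=s+\I t$.

Let $E\to\Sigma^\circ$ be a Hermitian bundle of rank $n\geqslant2$. Fix a unitary connection $A_0$ and a trace-free $\Phi_0\in\Omega^{1,0}(\End E)$ which, in a unitary frame over the cylinder at $p\in S$, have the form
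\[\dd_{A_0}=\dd+\I\diag(\alpha_{p,1},\ldots,\alpha_{p,n})\,\dd\arg z,\qquad \Phi_0=\diag(\theta_{p,1},\ldots,\theta_{p,n})\,\dd w.\]
The real numbers $\alpha_{p,j}$ are the parabolic weights, and $\theta_{p,j}\in\mathbb C[z^{-1}]$. The pole is \emph{irregular} if some $\theta_{p,j}$ is nonconstant. Put $\kappa=\frac1n\tr F_{A_0}$ and $\mu=\frac{\I}{2\pi}\int\kappa$.

\begin{definition}
The moduli space $\M$ consists of the solutions of
\[F_A+[\Phi,\Phi^*]=\kappa\,\mathrm{Id},\qquad\bar\partial_A\Phi=0,\]
modulo unitary gauge transformations of determinant one. Here $A-A_0$ and $\Phi-\Phi_0$ are trace-free. They and the gauge transformations lie in the weighted Sobolev spaces of \cite[Sec.~2]{BB}.
\end{definition}

The form $\kappa$ does not affect the connection on $\End E$. Adding a compactly supported scalar form to $A_0$ does not change the Riemannian manifold $\M$, so we may arrange that $\kappa$ vanishes on any given disk in $\Sigma^\circ$. The following assumption excludes reducible solutions.

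\begin{assumption}\label{generic}
For $0<k<n$ and all subsets $J_p\subset\{1,\ldots,n\}$ with $|J_p|=k$,
\[k\mu-\sum_{p\in S}\sum_{j\in J_p}\alpha_{p,j}\notin\mathbb Z.\]
\end{assumption}

For a solution $(A,\Phi)$, put $\D=\bar\partial_A+\ad\Phi$. We regard a variation of $(A,\Phi)$ as the trace-free $\End E$-valued $1$-form $\dot A^{0,1}+\dot\Phi$. Such a form $X$ is \emph{harmonic} if $X\in L^2$ and $\D X=\D^*X=0$. The \emph{energy} of a section $u$ of $\End E$ is
\[Q(u)=\int_{\Sigma^\circ}|\nabla_Au|^2+|[\Phi,u]|^2+|[\Phi^*,u]|^2.\]
Both $Q(u)$ and the $L^2$ norm $\|X\|$ are conformally invariant.

We use the following foundational results. They are due to Hitchin and Simpson \cite{Hit1,Sim1} when $S=\varnothing$. In general see \cite[Th.~0.1, Lem.~4.6, Sec.~5]{BB}, of which we take the trace-free part.

\begin{proposition}\label{found}
There is $\delta\in(0,1)$ such that the following hold.
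\begin{enumerate}[label=(\roman*)]
\item $\M$ is a complete hyperk\"ahler manifold, locally parametrized by smooth families of solutions. In its complex structure $I$, it is the moduli space of stable parabolic Higgs bundles with the prescribed determinant, weights and polar parts. Its tangent vectors are the harmonic forms, with the $L^2$ norm. The velocity of a path of Higgs bundles is the harmonic part of its derivative.
\item Each variation is an orthogonal sum $X+\D u+\D^*(v\,\mathrm{dvol})$, where $X$ is harmonic and $u,v$ are bounded trace-free sections of finite energy. Integration by parts against such sections has no boundary terms, and
\[\|\D u\|^2=\|\D^*(u\,\mathrm{dvol})\|^2=\tfrac12Q(u).\]
\item On each cylinder, every solution satisfies $|A-A_0|+|\Phi-\Phi_0|=O(\e^{-\delta s})$ in a suitable gauge, with norms taken in the cylindrical metric. Every harmonic form satisfies $\e^{\delta s}X\in L^2$.
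\end{enumerate}
\end{proposition}

The bounds in (iii) depend on the solution. In contrast, \emph{the positive constants $c,C$ below never depend on the point of $\M$}. They may change from line to line.

The coefficients $h_2,\ldots,h_n$ of the characteristic polynomial of $\Phi$ are meromorphic differentials with poles of bounded order. So $H=(h_2,\ldots,h_n)$ takes values in a finite dimensional space, on which we fix a norm. Put
\[R=3+|H|,\qquad\Lambda=\log R.\]

\subsection{Local estimates}
Consider a solution over a domain in the $w$-plane. Write $\Phi=\varphi\,\dd w$, $\nabla=\nabla_A$ and $\Delta=4\partial_w\partial_{\bar w}$. On $\End E$ we have $[\nabla_w,\nabla_{\bar w}]=-\ad[\varphi,\varphi^*]$. Let $f$ be a holomorphic endomorphism that commutes with $\varphi$. Then
\begin{equation}\label{lap}
\nabla^*\nabla f=-2[[\varphi,\varphi^*],f]=-2[\varphi,[\varphi^*,f]].
\end{equation}
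Hence $\frac14\Delta|f|^2=|\nabla_wf|^2+|[\varphi^*,f]|^2$, and where $f\neq0$,
\begin{equation}\label{boch}
\Delta\log|f|^2\geqslant4\,|[\varphi^*,f]|^2/|f|^2.
\end{equation}
The case $f=\varphi$ of the next lemma is Simpson's estimate \cite{Sim2}.

\begin{lemma}\label{simpson}
Let $f$ be as above on a disk of radius $\varrho$. Suppose that its eigenvalues have modulus at most $m$ and that $|[\varphi^*-f^*,f]|\leqslant m|f|$. Then $|f|\leqslant C(m+\varrho^{-1})$ at the center, where $C$ depends only on $n$.
\end{lemma}
\begin{proof}
A nonzero nilpotent matrix is not normal. By compactness, $|[f^*,f]|\geqslant c|f|^2$ wherever $|f|\geqslant Cm$. After enlarging $C$, \eqref{boch} gives $\Delta\log|f|^2\geqslant c|f|^2$ at these points. The function $v=8c^{-1}\varrho^2(\varrho^2-|w|^2)^{-2}$ solves $\Delta\log v=cv$. At a maximum of $|f|^2/v$ we therefore have $|f|\leqslant Cm$ or $|f|^2\leqslant v$. Since $v$ is smallest at the center, both cases give the result.
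\end{proof}

\begin{lemma}\label{elliptic}
Fix $K$ and consider a solution on a disk of radius $\varrho$. The following estimates hold at the center, with $C=C(n,K)$.
\begin{enumerate}[label=(\roman*)]
\item If $|[\varphi,\varphi^*]|\leqslant K\varrho^{-2}$, then every section $u$ of $\End E$ satisfies $\varrho|\nabla u|\leqslant C(\sup|u|+\varrho^2\sup|\nabla^*\nabla u|)$.
\item If $|\varphi|\leqslant K\varrho^{-1}$, then $|\nabla\varphi|\leqslant C\varrho^{-2}$, and $|X|\leqslant C\varrho^{-1}\|X\|$ for harmonic $X$. If also $|\nabla^*\nabla u|\leqslant K\varrho^{-2}|u|$, then $|\nabla u|\leqslant C\varrho^{-2}\|u\|_{L^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale to $\varrho=1$. The curvature of $\End E$ is bounded, so on a smaller disk there is a gauge in which the connection form is bounded in $W^{1,4}$ \cite{Uhl}. Apply the interior $L^p$ estimates for $\nabla^*\nabla$ and $\D+\D^*$, using \eqref{lap} for $\varphi$.
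\end{proof}

\begin{lemma}\label{dist}
For $x,y$ in the same component of $\M$, $R(y)\leqslant C(R(x)+d(x,y))^n$. In particular $\Lambda\leqslant C\Lambda(x)$ on the unit ball about $x$.
\end{lemma}
\begin{proof}
Fix a closed disk $U\subset\Sigma^\circ$. The function $\|\Phi\|_{L^2(U)}$ is $1$-Lipschitz on $\M$, and it is at most $CR$ by Lemma \ref{simpson}. Conversely $\int_U|h_j|^{2/j}\leqslant C\|\Phi\|_{L^2(U)}^2$. Since $h_j$ lies in a finite dimensional space, $R\leqslant C(1+\|\Phi\|_{L^2(U)})^n$.
\end{proof}

The logarithms in Theorem \ref{main} come from the next inequality. We write $\bar v$ for the mean of a function $v$ over $\Sigma$.

\begin{lemma}\label{trud}
Let $q>1$. If $\rho\geqslant0$, $\int_\Sigma\rho=1$ and $v\in W^{1,2}(\Sigma)$, then
\[\int_\Sigma\rho\,|v-\bar v|^2\leqslant C_q(1+\log\|\rho\|_{L^q})\,\|\dd v\|^2.\]
\end{lemma}
\begin{proof}
Trudinger's inequality \cite{Tru} gives $\|v-\bar v\|_{L^{2p}}^2\leqslant Cp\|\dd v\|^2$ for all $p\geqslant1$. Let primes denote conjugate exponents and take $p=q'(1+\log\|\rho\|_{L^q})$. By interpolation, $\|\rho\|_{L^{p'}}\leqslant\|\rho\|_{L^q}^{q'/p}\leqslant\e$. Now apply H\"older's inequality.
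\end{proof}

A function on $\Sigma^\circ$ with finite Dirichlet integral belongs to $W^{1,2}(\Sigma)$. By Kato's inequality, this applies to $|u|$ whenever $Q(u)<\infty$.

\section{Analysis near the Poles}

We show that every solution is close to its model once $|z|$ is smaller than a fixed multiple of $R^{-1}$. On a cylinder, norms refer to the metric $|\dd w|^2$. We write $\Sigma(\tau)$ for the complement in $\Sigma^\circ$ of the cylinders $\{s>\tau\}$.

\subsection{The Higgs field}

\begin{proposition}\label{pole}
There are $c,C$ such that, with $\omega(s)=C\e^{-c(s-\Lambda)}$, the following estimates hold on each cylinder for $s\geqslant\Lambda+C$ and all $a,b\in\End E$:
\begin{gather}
|[\varphi,\varphi^*]|\leqslant\omega,\label{poleF}\\
|\langle[\nabla_w\varphi,a],b\rangle|\leqslant\omega\,\big(|a||b|+|[\varphi,a]|\,|[\varphi^*,b]|\big).\label{poleD}
\end{gather}
\end{proposition}
\begin{proof}
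Let $\theta_1,\ldots,\theta_\ell$ be the distinct polynomials among the $\theta_{p,j}$, with multiplicities $n_i$. Write $\theta_i=\sum_{k=0}^m\theta_{i,k}\e^{kw}$, and let $d_{ij}$ be the degree of $\theta_i-\theta_j$ for $i\neq j$. Fix $\epsilon\in(0,1)$ such that all nonzero differences $\theta_{i,k}-\theta_{j,k}$ have modulus at least $10\epsilon$. We work on $s\geqslant\Lambda+C$ and enlarge $C$ finitely many times.

\emph{Step 1: the eigenvalues.} By Proposition \ref{found}(iii), $\varphi$ differs from the normal matrix $\varphi_0$ by $O(\e^{-\delta s})$. So its eigenvalues are $\theta_{p,j}+o(1)$. Consider the polynomial in $y$
\[G_i(y,z)=z^{\sum_{j\neq i}n_jd_{ij}}\det(\theta_i+y-\varphi).\]
As $z\to0$ it converges to a polynomial $G_i(y,0)$ that is independent of the solution. This limit has a zero of order $n_i$ at $y=0$ and no other zero in $|y|\leqslant\epsilon$. The coefficients of $G_i$ are thus holomorphic on $|z|\leqslant1$, and they are bounded by $CR$ on $|z|=1$. By the Schwarz lemma they differ from their limits by at most $CR|z|$. Rouch\'e's theorem shows that, for $s\geqslant\Lambda+C$, exactly $n_i$ eigenvalues of $\varphi$ lie within $\epsilon$ of $\theta_i$.

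Let $P_i$ be the corresponding holomorphic spectral projectors. Write
\[\varphi=\sum_i\theta_iP_i+\psi=\sum_{k=0}^m\e^{kw}Z_k+\psi,\qquad Z_k=\sum_i\theta_{i,k}P_i.\]
The eigenvalues of $\psi$ have modulus at most $\epsilon$. We have
\[\psi P_i=\frac1{2\pi\I}\oint_{|y|=2\epsilon}y\,(\theta_i+y-\varphi)^{-1}\dd y,\]
and the integral vanishes if $\varphi$ is replaced by $\varphi_0$. Hence
\begin{equation}\label{apriori}
|\psi|=O(\e^{-\delta s}),
\end{equation}
so far with a constant that depends on the solution.

\emph{Step 2: almost orthogonality.} Put $\omega_0=\e^{-c(s-\Lambda)}$ and $\omega_k=\exp(-c\,\e^{ks})$ for $k\geqslant1$. Since $c$ may decrease, $\omega_k$ absorbs powers of $\e^s$ when $k\geqslant1$. We claim that every spectral projector $\Pi$ of $Z_k$ satisfies
\begin{equation}\label{orth}
|\Pi|\leqslant C,\qquad|\Pi-\Pi^*|\leqslant C\omega_k.
\end{equation}
An endomorphism $g$ that commutes with $\varphi$ commutes with $\Pi$. So \eqref{orth} implies
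\begin{equation}\label{comm}
|[Z_k^*,g]|\leqslant C\omega_k|g|\qquad\text{if }[\varphi,g]=0.
\end{equation}

We argue by descending induction on $k$. Assume \eqref{orth} for the indices larger than $k$, and put $f=\varphi-\sum_{j>k}\e^{jw}Z_j$. Then $|[\varphi^*-f^*,g]|\leqslant C\omega_{k+1}|g|$ if $[\varphi,g]=0$. Lemma \ref{simpson} on unit disks gives $|f|\leqslant C\e^{ks}$. With respect to the image of $\Pi$ and its orthogonal complement,
\[\Pi=\begin{pmatrix}1&Y\\0&0\end{pmatrix},\qquad f=\begin{pmatrix}f_1&f_1Y-Yf_2\\0&f_2\end{pmatrix}.\]
The operator $Y\mapsto\e^{-kw}(f_1Y-Yf_2)$ is bounded and its eigenvalues are bounded away from zero, so its inverse is bounded. This gives $|Y|\leqslant C$. The upper right block of $[f,\Pi^*]$ is $Yf_2-f_1Y$, so it also gives $|[f^*,\Pi]|\geqslant c\,\e^{ks}|Y|$.

The bounded function $v=\log(|\Pi|^2/\operatorname{rank}\Pi)$ is comparable to $|Y|^2$. By \eqref{boch},
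\[\Delta v\geqslant c\,\e^{2ks}v-C\omega_{k+1}.\]
If $v\leqslant C$ and $\Delta v\geqslant\beta^2v-\eta$ on a disk of radius $\varrho$, comparison with the radial solution gives $v\leqslant C\e^{-\beta\varrho/2}+\eta\beta^{-2}$ at the center. For $k\geqslant1$ we use unit disks. For $k=0$ we use disks of radius $(s-\Lambda-C)/2$ in the $w$-plane. This proves \eqref{orth}.

\emph{Step 3: the curvature.} By \eqref{comm}, Lemma \ref{simpson} applies to $f=\psi$ and gives $|\psi|\leqslant C$. The function $\log|\psi|+\delta s$ is subharmonic by \eqref{boch} and bounded above by \eqref{apriori}. The maximum principle on the punctured disk now gives the uniform bound $|\psi|\leqslant C\omega_0$.

By \eqref{comm} and its adjoint, $|[Z_j,Z_k^*]|\leqslant C\omega_{\max(j,k)}$ and $|[\psi,Z_k^*]|\leqslant C\omega_k$. Expanding $[\varphi,\varphi^*]$, we obtain \eqref{poleF}.

\emph{Step 4: the derivative.} Lemma \ref{elliptic}(i) now applies on unit disks. With \eqref{lap} it gives $|\nabla\psi|\leqslant C\omega_0$. For $\Pi$ as in \eqref{orth} we have $|\nabla^*\nabla(\Pi-\Pi^*)|\leqslant C\omega_k$. For $k=0$ this follows from \eqref{lap} and \eqref{poleF}. For $k\geqslant1$ it follows from \eqref{lap}, since $[\varphi^*,\Pi]=[\varphi^*,\Pi-\Pi^*]$ and $|\varphi|\leqslant C\e^{ms}$. As $\nabla_w\Pi^*=0$, we get $|\nabla_w\Pi|\leqslant C\omega_k$. Therefore
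\[\Big|\nabla_w\varphi-\sum_i\theta_i'P_i\Big|\leqslant C\omega_0,\qquad\theta_i'=\partial_w\theta_i.\]

Each $P_i$ is a product of projectors $\Pi$, so it is bounded. Put $a_{ij}=P_iaP_j$. Then
\[\Big\langle\Big[\sum_i\theta_i'P_i,a\Big],b\Big\rangle=\sum_{d_{ij}\geqslant1}(\theta_i'-\theta_j')\tr\big(a_{ij}(b^*)_{ji}\big).\]
Since $[\varphi,a]_{ij}=(\theta_i-\theta_j)a_{ij}+[\psi,a_{ij}]$, we have $|a_{ij}|\leqslant C\e^{-d_{ij}s}|[\varphi,a]|$ when $d_{ij}\geqslant1$. In the same way $|(b^*)_{ji}|\leqslant C\e^{-d_{ij}s}|[\varphi^*,b]|$. The sum is thus at most $C\e^{-s}|[\varphi,a]|\,|[\varphi^*,b]|$, and \eqref{poleD} follows.
\end{proof}

\subsection{Harmonic forms}

\begin{proposition}\label{nonconc}
There are $q>1$ and $C$ such that every harmonic form with $\|X\|=1$ satisfies $\big\||X|^2\big\|_{L^q(\Sigma)}\leqslant R^C$ in the smooth metric of $\Sigma$.
\end{proposition}
\begin{proof}
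Fix a constant $C'$. Each point of $\Sigma(\Lambda+C')$ is the center of a disk of radius $cR^{-1}$ in $\Sigma^\circ$ on which the eigenvalues of $\Phi$ are at most $R^C$. By Lemma \ref{simpson},
\begin{equation}\label{poly}
|\Phi|\leqslant R^C\quad\text{on }\Sigma(\Lambda+C'),
\end{equation}
where $C$ depends on $C'$. Lemma \ref{elliptic}(ii) gives $|X|\leqslant R^C$ on any such set. This proves the proposition if $S=\varnothing$.

On a cylinder, write $X=a\,\dd\bar w+b\,\dd w$. The equations $\D^*X=0$ and $\D X=0$ read $\nabla_wa=[\varphi^*,b]$ and $\nabla_{\bar w}b=[\varphi,a]$. Equivalently,
\[\nabla_sX=BX,\qquad B(a,b)=\big(\I\nabla_ta+2[\varphi^*,b],\ -\I\nabla_tb+2[\varphi,a]\big).\]
Let $\|\cdot\|_s$ and $\langle\cdot,\cdot\rangle_s$ denote the $L^2$ norm and product on the circle at $s$. The operator $B$ is symmetric on each circle. Put $y(s)=\|X\|_s^2$ and $W=\|[\varphi,a]\|_s^2+\|[\varphi^*,b]\|_s^2$. By unique continuation, $y>0$. Using $\nabla_s\varphi=-\I\nabla_t\varphi=\nabla_w\varphi$, we compute
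\begin{gather*}
\|BX\|_s^2=\|\nabla_tX\|_s^2+4W+4\operatorname{Re}\langle[\nabla_w\varphi,a],b\rangle_s,\\
y'=2\langle BX,X\rangle_s,\qquad y''=4\|BX\|_s^2+2\langle[\nabla_s,B]X,X\rangle_s.
\end{gather*}
The entries of $[\nabla_s,B]$ are the curvature and $2\ad\nabla_w\varphi$ with its adjoint. By Proposition \ref{pole}, $|\langle[\nabla_s,B]X,X\rangle_s|\leqslant C\omega(y+W)$. Where $\omega$ is small we obtain
\begin{equation}\label{convex}
\|\nabla_tX\|_s^2+W\leqslant\|BX\|_s^2+y,\qquad y''\geqslant(4-C\omega)\|BX\|_s^2-C\omega y.
\end{equation}

Put $\nu=y'/y$. Since $y'^2\leqslant4y\|BX\|_s^2$, we have $\nu'\geqslant-C\omega(1+\nu^2)$, that is,
\[(\arctan\nu)'\geqslant-C\omega.\]
Choose $s_0=\Lambda+C'$ so that \eqref{convex} holds for $s\geqslant s_0$ and $C\int_{s_0}^\infty\omega\leqslant\arctan\delta-\arctan(\delta/2)$. Since $\e^{2\delta s}y$ is integrable, $\nu\leqslant-\delta$ for arbitrarily large values of $s$. It follows that $\nu\leqslant-\delta/2$ for all $s\geqslant s_0$. As $\int y\,\dd s\leqslant C$, we conclude that
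\[y(s)\leqslant C\e^{-\delta(s-s_0)/2}\qquad(s\geqslant s_0+1).\]

By \eqref{convex}, $\|\nabla X\|_s^2\leqslant C(y''+y)$. Integrating against a cutoff function bounds the integral of $|\nabla X|^2$ over $[s,s+1]\times S^1$ by $C\int_{s-1}^{s+2}y$. The inequalities of Kato and Sobolev then give, for $1<q\leqslant2$ and $s\geqslant s_0+2$,
\[\int_{[s,s+1]\times S^1}|X|^{2q}\,\dd s\,\dd t\leqslant C\e^{-\delta(s-s_0)/2}.\]
Passing to the metric of $\Sigma$ multiplies the integrand by at most $C\e^{2(q-1)s}$. For $q=1+\delta/8$, the sum of these integrals is at most $C\e^{\delta s_0/4}\leqslant R^C$.
\end{proof}

\section{Linear Analysis}

The quadratic form $Q$ belongs to the linearized Hitchin operator, as in \cite[Sec.~4]{CL}. We bound it from below at every point of $\M$.

\begin{theorem}\label{gap}
Every trace-free section $u$ of $\End E$ of finite energy satisfies
\[\|u\|_{L^2(\Sigma)}^2\leqslant C\Lambda\,Q(u).\]
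\end{theorem}
\begin{proof}
Let $\epsilon_0>0$ be the least distance from $\mathbb Z$ of the numbers in Assumption \ref{generic}. The holonomies of $A$ around two circles of a cylinder differ, up to conjugation, by at most the integral of $|F_A|$ between them. By \eqref{poleF} and Proposition \ref{found}(iii), we can fix $s_1=\Lambda+C$ with the following property. On any circles $s\geqslant s_1$, one for each pole and oriented by $\arg z$, the holonomies have eigenvalues $\exp(-2\pi\I\alpha'_{p,j})$ with
\begin{equation}\label{hol}
\sum_{p,j}|\alpha'_{p,j}-\alpha_{p,j}|\leqslant\epsilon_0/4.
\end{equation}

Since $Q(u^*)=Q(u)$, it suffices to treat Hermitian sections. Let $\lambda$ be the infimum of $Q(u)$ over trace-free Hermitian $u$ with $\|u\|_{L^2}=1$. A minimizing sequence is bounded in $W^{1,2}_{\mathrm{loc}}(\Sigma^\circ)$ and, by Kato's inequality, in $L^4(\Sigma)$. So a minimizer $u$ exists. We show that $\lambda\Lambda$ cannot be smaller than a fixed constant.

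\emph{Step 1: a small eigenvalue splits the bundle.} We may assume $\lambda\leqslant1$. The Euler--Lagrange equation gives $|\nabla^*\nabla u|\leqslant C(1+|\Phi|^2)|u|$. By \eqref{poly} and Lemma \ref{elliptic}(ii), $|\nabla u|\leqslant R^C$ on $\Sigma(s_1+2)$.

Let $v_1\leqslant\cdots\leqslant v_n$ be the eigenvalues of $u$. They satisfy $|\dd v_j|\leqslant|\nabla u|$, so $\|\dd v_j\|^2\leqslant\lambda$. We have $\sum\bar v_j=0$, and $\sum\bar v_j^2\geqslant1-C\lambda$ by the Poincar\'e inequality. For small $\lambda$ there is thus a $k$ with $\bar v_{k+1}-\bar v_k\geqslant8\tau$, where $\tau>0$ depends only on $n$.

Let $x\in\Sigma(s_1+1)$. By the gradient bound, $v_j(x)$ is within $\tau$ of the average of $v_j$ over a disk of radius $\tau R^{-C}$ about $x$. Apply Lemma \ref{trud} to the normalized characteristic function of this disk. We get
\[|v_j(x)-\bar v_j|\leqslant\tau+C\sqrt{\lambda\Lambda}.\]
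If $\lambda\Lambda$ is small, then $v_{k+1}-v_k\geqslant4\tau$ at every point of $\Sigma(s_1+1)$. The first $k$ eigenvalues then define a smooth subbundle $V$ over this set, with orthogonal projector $P$. In an eigenbasis of $u$, the nonzero entries of $\nabla P$ and $[\Phi,P]$ are entries of $\nabla u$ and $[\Phi,u]$ divided by $v_i-v_j$ with $i\leqslant k<j$. Therefore
\begin{equation}\label{proj}
\int_{\Sigma(s_1+1)}|\nabla P|^2+|[\Phi,P]|^2\leqslant C\lambda.
\end{equation}

\emph{Step 2: the degree of $V$.} Choose $s_2\in[s_1,s_1+1]$ such that the integral of $|\nabla P|^2$ over the circles $s=s_2$ is at most $C\lambda$ in the cylindrical metric. The induced connection on $V$ satisfies
\[\tr F_V=k\kappa-\tr(P[\Phi,\Phi^*])+\tr(P\,\nabla P\wedge\nabla P).\]
Moreover $\tr(P[\varphi,\varphi^*])=|P\varphi(1-P)|^2-|(1-P)\varphi P|^2$, which is bounded in absolute value by $|[\varphi,P]|^2$. By \eqref{proj},
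\[\Big|\frac{\I}{2\pi}\int_{\Sigma(s_2)}\tr F_V-k\mu\Big|\leqslant C\lambda.\]
Let $\exp(-2\pi\I\beta_p)$ be the holonomy of $\det V$ around the boundary circle at $p$. By Stokes' theorem, $\frac{\I}{2\pi}\int\tr F_V\equiv\sum_p\beta_p$ modulo $\mathbb Z$.

On the boundary circles, $A$ differs from the induced connection on $V\oplus V^\perp$ by at most $C\sqrt\lambda$ in $L^1$. So their holonomies differ by at most $C\sqrt\lambda$. For small $\lambda$, \eqref{hol} shows that $\sum\beta_p$ is within $\epsilon_0/2$ of $\sum_p\sum_{j\in J_p}\alpha_{p,j}$ modulo $\mathbb Z$, for some subsets $J_p$ with $k$ elements. If $C\lambda<\epsilon_0/2$, this contradicts the definition of $\epsilon_0$. Hence $\lambda\Lambda\geqslant c$.
\end{proof}

\begin{corollary}\label{key}
Let $u$ be a section of $\End E$ of finite energy, and let $u_0=\frac1n\int_\Sigma\tr u$. For every harmonic form $X$,
\[\int_\Sigma|u-u_0\,\mathrm{Id}|^2\,|X|^2\leqslant C\Lambda\,Q(u)\,\|X\|^2.\]
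\end{corollary}
\begin{proof}
Normalize $\|X\|=1$. By Proposition \ref{nonconc} and Lemma \ref{trud}, $\int|v-\bar v|^2|X|^2\leqslant C\Lambda\|\dd v\|^2$ for all $v\in W^{1,2}(\Sigma)$. Taking $v=\tr u$ settles the trace part. For trace-free $u$ take $v=|u|$. Then $\|\dd v\|^2\leqslant Q(u)$, and $\bar v^2\leqslant C\Lambda Q(u)$ by Theorem \ref{gap}.
\end{proof}

\section{Global Estimates for the Metric}

\subsection{The curvature}
Take a smooth family of solutions over a coordinate chart of $\M$, with coordinate vector fields $\partial_i$. There are infinitesimal gauge transformations $\gamma_i$ such that $X_i=\partial_i(A,\Phi)-\D\gamma_i$ is harmonic. Define $\widehat\nabla_i=\partial_i+\ad\gamma_i$. This is a metric connection on the trivial bundle of $\End E$-valued forms over the chart. Its curvature is $\ad\Theta_{ij}$, where $\Theta_{ij}=\partial_i\gamma_j-\partial_j\gamma_i+[\gamma_i,\gamma_j]$. We have $[\widehat\nabla_i,\D]=\ad X_i$, and the Jacobi identity gives
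\begin{equation}\label{bianchi}
\widehat\nabla_iX_j-\widehat\nabla_jX_i=-\D\Theta_{ij}.
\end{equation}
So the harmonic part of $\widehat\nabla$ is metric and torsion free, and it is the Levi-Civita connection of $\M$. Let $\sigma_{ij}=\sigma(X_i,X_j)$ be the part of $\widehat\nabla_iX_j$ orthogonal to the harmonic forms. It is a tensor.

\begin{proposition}\label{second}
For unit harmonic forms $X,Y$ we have $\|\sigma(X,Y)\|\leqslant C\Lambda^{1/2}$.
\end{proposition}
\begin{proof}
Write $\sigma=\sigma(X,Y)$. Differentiating $\D X_j=0$ and $\D^*X_j=0$ gives the pointwise bound $|\D\sigma|+|\D^*\sigma|\leqslant C|X||Y|$. By Proposition \ref{found}(ii), $\sigma=\D u+\D^*(v\,\mathrm{dvol})$ with $u,v$ trace-free and $Q(u)+Q(v)=2\|\sigma\|^2$. By the Cauchy--Schwarz inequality and Corollary \ref{key},
\[\|\sigma\|^2=\langle\D^*\sigma,u\rangle+\langle\D\sigma,v\,\mathrm{dvol}\rangle\leqslant C\int(|u|+|v|)|X||Y|\leqslant C\Lambda^{1/2}\|\sigma\|.\qedhere\]
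\end{proof}

Choose the coordinates so that the $X_i$ are orthonormal at the given point. With real inner products, the Gauss equation is
\[\langle\Rm(X_i,X_j)X_k,X_l\rangle=\langle[\Theta_{ij},X_k],X_l\rangle+\langle\sigma_{jk},\sigma_{il}\rangle-\langle\sigma_{ik},\sigma_{jl}\rangle.\]
The last two terms are at most $C\Lambda$ in absolute value. By \eqref{bianchi}, $\D\Theta_{ij}=\sigma_{ji}-\sigma_{ij}$, so $Q(\Theta_{ij})\leqslant C\Lambda$. By Corollary \ref{key}, the first term is at most $C(\Lambda Q(\Theta_{ij}))^{1/2}\leqslant C\Lambda$. Hence
\[|\Rm|\leqslant C\Lambda.\]
By Lemma \ref{dist}, $|\Rm|\leqslant C\Lambda(x)$ on the unit ball about $x$. The metric is Ricci-flat, so it is a stationary Ricci flow. Shi's local estimates \cite{Shi} at the scale $\Lambda(x)^{-1/2}$ give $|\nabla^k\Rm|\leqslant C_k\Lambda^{1+k/2}$.

\begin{remark}
Without Assumption \ref{generic}, the same proof gives $|\Rm|\leqslant C(\Lambda+\lambda^{-1})$ at every irreducible solution, where $\lambda$ is the first eigenvalue of $Q$ on trace-free sections.
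\end{remark}

\subsection{The injectivity radius}

\begin{proposition}\label{loop}
Every nonconstant geodesic loop at $x\in\M$ has length at least $c\,\Lambda(x)^{-1/2}$.
\end{proposition}
\begin{proof}
Let the loop have unit speed and length $\ell\leqslant1$, and write $\Lambda=\Lambda(x)$. Lift it to a path of solutions $x(\tau)$, $0\leqslant\tau\leqslant\ell$, whose velocity $X(\tau)$ is harmonic. The geodesic equation says $X'=\sigma(X,X)$. Put $X_0=X(0)$. By Proposition \ref{second} and Lemma \ref{dist},
\begin{equation}\label{chord}
\operatorname{Re}\langle x(\ell)-x(0),X_0\rangle\geqslant\ell-C\Lambda^{1/2}\ell^2.
\end{equation}
The endpoints differ by a unitary gauge transformation $g$. So $x(\ell)-x(0)=g^{-1}\D g$, where $\D$ is the operator at $x(0)$. In particular $\|\D g\|\leqslant\ell$. Since $g$ is unitary, $|\partial_Ag|=|\bar\partial_Ag|$ and $|[\Phi^*,g]|=|[\Phi,g]|$. Thus $Q(g)\leqslant2\ell^2$.

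Let $g_0=\frac1n\int\tr g$. As $X_0$ is harmonic, $\langle\D g,X_0\rangle=0$. Corollary \ref{key} gives
\[|\langle g^{-1}\D g,X_0\rangle|=|\langle\D g,(g-g_0)X_0\rangle|\leqslant C\Lambda^{1/2}\ell^2.\]
Together with \eqref{chord}, this yields $\ell\leqslant C\Lambda^{1/2}\ell^2$.
\end{proof}

By the curvature bound, the conjugate radius at $x$ is at least $c\,\Lambda(x)^{-1/2}$. Klingenberg's lemma and Proposition \ref{loop} give the same bound for $\inj(x)$. This completes the proof of Theorem \ref{main}.

\subsection{The Hitchin fibers}

\begin{proposition}\label{diam}
In the setting of Theorem \ref{sharp}, $\diam H^{-1}(H(x))\leqslant C\Lambda(x)^{1/2}$ for all $x\in\M$.
\end{proposition}
\begin{proof}
Recall that $\M$ is quasi-projective and that $H$ is proper and surjective, with fibers of pure dimension $d=\frac12\dim_{\mathbb C}\M$. Over a Zariski open subset $\mathcal B'$ of the base, $H$ is smooth with connected fibers \cite{Hit2,BNR,Lau,Nit}. Fix a projective embedding of $\M$, with hyperplane class $\eta$.

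Let $x,y$ lie in a fiber $F$ over $\mathcal B'$. The quadrics through $x$ and $y$ have no other common point. So $d-1$ general ones cut $F$ in a curve $\Gamma$ through $x$ and $y$, which is connected because it is a complete intersection of ample divisors. Its area is at most $\int_F[\omega_I](2\eta)^{d-1}$, where $\omega_I$ is the K\"ahler form. This number does not depend on $F$, since $\mathcal B'$ is connected.

Put $\varrho=c\,\Lambda(x)^{-1/2}$. By Theorem \ref{main} and the monotonicity formula, $\Gamma$ has area at least $c\varrho^2$ in each ball of radius $\varrho$ centered on $\Gamma$. As $\Gamma$ is connected, there are at least $d(x,y)/(2\varrho)$ disjoint balls of this kind. Hence $d(x,y)\leqslant C/\varrho$.

The map $H$ is open, since it is equidimensional. So two points of an arbitrary fiber are limits of pairs of points in a common fiber over $\mathcal B'$. The estimate passes to the limit.
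\end{proof}

\section{Sharpness}

\subsection{Thin rational curves}

\begin{lemma}\label{thin}
Let $f$ be a nonconstant holomorphic map from $\CP$ to a complete K\"ahler manifold. Write the coordinate on $\CP$ as $\zeta=\e^{s+\I t}$, and suppose that $|f_*\partial_t|\leqslant\epsilon$ everywhere. Then some holomorphic sectional curvature along $f(\CP)$ is at least $\epsilon^{-2}$, and $\inj\leqslant\pi\epsilon$ at some point of $f(\CP)$.
\end{lemma}
\begin{proof}
Write the induced metric as $\e^{2v}(\dd s^2+\dd t^2)$. Then $v\leqslant\log\epsilon$, and $v\leqslant s+O(1)$ as $s\to-\infty$. Suppose that the first assertion fails. By the Gauss equation there is $K\in(0,\epsilon^{-2})$ with $\Delta v>-K\e^{2v}$ wherever $v$ is finite. Choose $a\in(\epsilon\sqrt K,1)$, and for $\tau\in\mathbb R$ put
\[u_\tau(s)=\log\frac{a}{\sqrt K\cosh a(s-\tau)},\qquad\Delta u_\tau=-K\e^{2u_\tau}.\]
On the half cylinder $\{s\leqslant\tau\}$, the function $\e^{v-u_\tau}$ is less than $1$ on the boundary and tends to $0$ as $s\to-\infty$. Its maximum is continuous in $\tau$. The maximum tends to $0$ as $\tau\to-\infty$ and to $\infty$ as $\tau\to\infty$. So for some $\tau$ it equals $1$ and is attained in the interior. There $\Delta v\leqslant\Delta u_\tau=-K\e^{2v}$, a contradiction.

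For the second assertion, note that $d(f(\zeta),f(|\zeta|))\leqslant\pi\epsilon$. If $\inj>\pi\epsilon$ on $f(\CP)$, minimizing geodesics give a homotopy from $f$ to $\zeta\mapsto f(|\zeta|)$. This map factors through an interval, so $f$ is null-homotopic. But the integral of the K\"ahler form over $f$ is positive.
\end{proof}

We now construct such curves in $\M$. Let $U=\{|z|<1\}\subset\Sigma^\circ$ be a coordinate disk with center $p$. Let $(\mathcal E',\Phi')$ be a trace-free parabolic Higgs bundle with the prescribed data along $S$, whose determinant is the prescribed one twisted by $\mathcal O(p)$. Assume that its spectral curve is integral. Assume also that in a holomorphic frame $e_1,\ldots,e_n$ over $U$,
\begin{equation}\label{node}
\Phi'=\diag(y_1,\ldots,y_n)\,\dd z,\qquad|y_i|\leqslant KT|z|,\qquad|y_i-y_j|\geqslant K^{-1}T|z|\quad(i\neq j).
\end{equation}
Here $K$ is fixed and $T$ is large. For $\zeta\in\CP$, let $\mathcal E_\zeta\subset\mathcal E'$ be the sheaf of sections $\sum f_ie_i$ with $f_1(p)=\zeta f_2(p)$. It is preserved by $\Phi'$, because $\Phi'(p)=0$. It has the prescribed determinant, and it is stable because the spectral curve is integral. We obtain a holomorphic map
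\[f:\CP\to\M,\qquad f(\zeta)=[(\mathcal E_\zeta,\Phi')],\]
whose image lies in one Hitchin fiber. The Higgs field of $\mathcal E_0$ vanishes at $p$. That of $\mathcal E_1$ does not, as one sees in the frame $e_1+e_2,ze_1,e_3,\ldots,e_n$. So $f$ is nonconstant.

\begin{proposition}\label{hecke}
For large $T$, $|f_*\partial_t|^2\leqslant C/\log T$, where $C$ depends only on $n$ and $K$. Consequently,
\[\max_{f(\CP)}|\Rm|\geqslant c\log T,\qquad\min_{f(\CP)}\inj\leqslant C(\log T)^{-1/2}.\]
\end{proposition}
\begin{proof}
Let $P_i$ be the projector onto $e_i$ in the given frame, and put $J=\frac12(P_1-P_2)$. Choose a smooth logarithmic cutoff $\chi$ with $\chi=1$ for $|z|\leqslant T^{-1/2}$, $\chi=0$ for $|z|\geqslant1/2$, and $\|\dd\chi\|^2\leqslant C/\log T$.

The map $\exp(\I t\chi J)$ is a smooth isomorphism from $\mathcal E_\zeta$ to $\mathcal E_{\e^{\I t}\zeta}$. It has determinant one and commutes with $\Phi'$. It pulls back the holomorphic structure to $\bar\partial+\I t(\bar\partial\chi)J$. So $f_*\partial_t$ is the harmonic part of $\I(\bar\partial\chi)J$, and
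\[|f_*\partial_t|^2\leqslant\int|\bar\partial\chi|^2|J|^2,\]
where $|J|$ is taken in the harmonic metric of $\mathcal E_\zeta$.

For $T^{-1/2}\leqslant|z|\leqslant1/2$, Lemma \ref{simpson} on a disk of radius $|z|/2$ gives $|\varphi|\leqslant C(T|z|+|z|^{-1})\leqslant CT|z|$. Hence
\begin{equation}\label{Pi}
|P_i|=\Big|\prod_{j\neq i}\frac{\varphi-y_j}{y_i-y_j}\Big|\leqslant C
\end{equation}
on this annulus. This proves the first assertion, and Lemma \ref{thin} gives the others.
\end{proof}

\subsection{Closed surfaces}
We prove Theorem \ref{sharp}. Theorem \ref{main}, Proposition \ref{diam} and Lemma \ref{dist} give one inequality for each of the three quantities. We now prove the opposite inequalities.

\subsubsection{Curvature and injectivity radius}
Let $g$ be the genus. There is a point $p$ such that $L^n$ has no base point, where $L=K_\Sigma(-p)$. Indeed $\deg L^n=n(2g-3)\geqslant2g$, except when $g=2$ and $n\leqslant3$. For $g=n=2$, take a Weierstrass point, so that $L^2\cong K_\Sigma$. For $g=2$ and $n=3$, a base point would give a nonzero section of $K_\Sigma^2(-3p)$. There is none for general $p$, since $h^0(K_\Sigma^2)=3$.

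Choose $h\in H^0(L^n)$ with simple zeros and $h(p)\neq0$. The curve $y^n=h$ in the total space of $L$ is smooth and connected. Pushing forward a line bundle gives a bundle $\mathcal E'$ with a trace-free $L$-twisted Higgs field $\Phi''$ \cite{BNR}. Since the norm map is surjective, $\det\mathcal E'$ can be prescribed. Let $1_p$ be the canonical section of $\mathcal O(p)$ and put $\Phi'=T\,1_p\Phi''$. Then \eqref{node} holds on a fixed disk with a fixed $K$. We obtain curves $f_T$ for $T\geqslant1$.

By Lemma \ref{simpson}, $|\Phi|\leqslant CT$ on $\Sigma$ at each point of $f_T(\CP)$. The velocity of the path $T\mapsto f_T(\zeta)$ is the harmonic part of $\Phi/T$, so it is bounded. Hence $f_T(\CP)\subset B_{CT}$. Taking $T=r/C$ in Proposition \ref{hecke} gives the required bounds for the curvature and the injectivity radius.

\subsubsection{Diameter}
It remains to show that $\diam f_T(\CP)\geqslant c\sqrt{\log T}$. We construct a circle-valued function with small gradient. We may assume that $\kappa=0$ on $U$.

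Let $\mathcal U$ be the $T^{1/4}$-neighborhood of $f_T(\CP)$. On $\mathcal U$ we have $\|\Phi\|\leqslant CT$, so $|h_j|\leqslant CT^j$, and $\sup|\Phi|\leqslant CT$ by Lemma \ref{simpson}. Along a unit speed path in $\mathcal U$, the derivative of $h_j$ is at most $CT^{j-1}$ in $L^2$, and hence uniformly on $\Sigma$. Therefore the coefficients of $\det(y-\varphi/T)$ differ from their values on $f_T(\CP)$ by at most $CT^{-3/4}$.

Consider the annulus $\Omega=\{T^{-1/(2n)}\leqslant|z|\leqslant1/2\}$, whose length in the variable $\log|z|$ is $\ell\asymp\log T$. For $\frac12T^{-1/(2n)}\leqslant|z|\leqslant\frac34$ and $|y-y_i/T|=|z|/(4K)$, we have $|\prod_j(y-y_j/T)|\geqslant cT^{-1/2}$. By Rouch\'e's theorem, every solution in $\mathcal U$ has exactly one eigenvalue within $T|z|/(4K)$ of each $y_i$ there. Lemmas \ref{simpson} and \ref{elliptic} give $|\varphi|\leqslant CT|z|$ and $|\nabla\varphi|\leqslant CT^2|z|^2$ on $\Omega$.

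Let $V$ be the eigenline over $\Omega$ with eigenvalue near $y_1$, and let $P$ be its orthogonal projector. It is a smooth function of $\varphi/(T|z|)$, which stays in a compact set of matrices with distinct eigenvalues. So along a path with unit harmonic velocity $X$,
\[|\nabla P|\leqslant CT|z|,\qquad|\dot P|\leqslant C|X|/(T|z|).\]
Write the holonomy of $V$ around the circle $\log|z|=s$ as $\exp(-2\pi\I\beta_s)$, with $\beta_s$ continuous in $s$. The average of $\beta_s$ over $s$ defines a function $\beta:\mathcal U\to\mathbb R/\mathbb Z$. Up to an exact form, the derivative of the connection of $V$ is $\tr(P\dot A)+\tr(P[\dot P,\nabla P])$, which is bounded by $C|X|$. With the Euclidean metric in $z$, we get
\begin{equation}\label{beta}
|\dot\beta|\leqslant\frac C\ell\int_\Omega\frac{|X|}{|z|}\leqslant C\ell^{-1/2}.
\end{equation}

On $f_T(\CP)$, the line $V$ is spanned by $e_1$. There we may take $\beta_s$ to be the $s$-derivative of the circular mean of $\log|e_1|$. For a function $u$, let $\langle u\rangle$ denote its mean on the outer circle of $\Omega$ minus its mean on the inner circle. Then $\tilde\beta=\langle\log|e_1|\rangle/\ell$ is a continuous real lift of $\beta\circ f_T$.

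For $\zeta=0$ and $\zeta=\infty$, the bundle $\mathcal E_\zeta$ has a holomorphic frame $e_1',\ldots,e_n'$ of eigenvectors over $U$. These frames are $(ze_1,e_2,\ldots,e_n)$ and $(e_1,ze_2,e_3,\ldots,e_n)$ respectively. Since $|\varphi^*e_i'|\geqslant|\varphi e_i'|$, Hitchin's equation shows that $\log|e_i'|$ is subharmonic on $U$. Thus $\langle\log|e_i'|\rangle\geqslant0$. The function $\log|e_1'\wedge\cdots\wedge e_n'|$ is harmonic on $U$, and by \eqref{Pi} it differs from $\sum\log|e_i'|$ by at most $C$ on $\Omega$. Hence $0\leqslant\langle\log|e_1'|\rangle\leqslant C$. It follows that
\[\tilde\beta(\infty)=O(1/\ell),\qquad\tilde\beta(0)=-1+O(1/\ell).\]
So $f_T(\CP)$ contains two points at which the values of $\beta$ differ by $1/2$. Either their distance is at least $T^{1/4}$, or a minimizing geodesic between them lies in $\mathcal U$. In the second case \eqref{beta} shows that its length is at least $c\,\ell^{1/2}$. This completes the proof of Theorem \ref{sharp}.

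\subsection{Rank two irregular Higgs bundles over the projective line}
We prove Theorem \ref{irreg}. Let $D=\sum m_p\cdot\{p\}$ be the polar divisor, so $N=\deg D$. A point with $\theta_{p,1}=0$ has $m_p=1$, and its two weights are assumed to be distinct modulo $\mathbb Z$. We use the description in \cite[Sec.~2.2]{CL}. The Hitchin base $\mathcal B$ is an affine space of quadratic differentials modeled on $H^0(K_\Sigma^2(D))$. Every trace-free Higgs field with poles bounded by $D$ and determinant in $\mathcal B$ has the prescribed polar parts, and admits compatible flags.

Choose the coordinate so that $\infty\notin S$ and $0$ is a pole of order $m\geqslant2$. Put $G(z)=\prod_p(z-p)^{m_p}$, and write one element of $\mathcal B$ as $F(z)\,\dd z^2/G(z)$. Then $F$ has a pole of order exactly $m$ at $0$. Since $N\geqslant5$, the forms $\dd z^2/G$ and $z\,\dd z^2/G$ belong to $H^0(K_\Sigma^2(D))$. So for small $a\neq0$,
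\[\nu_a=\frac{F(z)-F(a)-F'(a)(z-a)}{G(z)}\,\dd z^2\in\mathcal B,\qquad|\nu_a|\leqslant C|a|^{-m-1}.\]
This differential vanishes at least to second order at $a$. Put $z=av$. As $a\to0$,
\[a^{2m-2}\nu_a\longrightarrow c_0\,\frac{mv^{m+1}-(m+1)v^m+1}{v^{2m}}\,\dd v^2,\qquad c_0\neq0,\]
locally uniformly on $\mathbb C^*$. The numerator has derivative $m(m+1)v^{m-1}(v-1)$. So it has a double root at $v=1$ and $m-1\geqslant1$ simple roots.

Two things follow for small $a$. First, $\nu_a$ has a simple zero, so its spectral curve is integral. Second, on a fixed disk about $v=1$, the coefficient of $\dd v^2$ in $\nu_a$ has modulus comparable to $T^2|v-1|^2$, where $T=|a|^{1-m}$.

Let $L=K_\Sigma(D-\{a\})$. The section $\nu_a/1_a^2$ of $L^2$ also defines an integral spectral curve. Pushing forward a line bundle of suitable degree gives a bundle $\mathcal E'$ with the required determinant, together with a trace-free $L$-twisted Higgs field $\Phi''$. Then $\Phi'=1_a\Phi''$ has determinant $\nu_a$. The eigenvalues of $\Phi''$ are distinct on the disk about $v=1$. Hence \eqref{node} holds, in a coordinate proportional to $v-1$, with $K$ independent of $a$.

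By Proposition \ref{hecke}, the fiber $H^{-1}(\nu_a)$ contains a point with $|\Rm|\geqslant c\log T$. On this fiber $\Lambda\leqslant C\log T$, while $|\Rm|\leqslant C\Lambda$ by Theorem \ref{main}. So at this point $|\Rm|\asymp\Lambda\asymp\log T$. Letting $a\to0$ proves Theorem \ref{irreg}.

\end{document}
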